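\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Blow-up for the biharmonic NLS without symmetry]{On the focusing biharmonic nonlinear Schr\"odinger equation: blow-up without symmetry and traveling waves with negative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

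\begin{abstract}
We study the equation
$$
iu_t+\Delta^2u-|x|^{-b}|u|^\alpha u=0,\qquad x\in\R^N,\quad N\geq1,\quad b\geq0,
$$
without any symmetry assumption. If $N\alpha+2b>28/3$, we prove that every $H^2$ solution with negative energy and $|x|^{2/3}u_0\in L^2$ blows up in finite time. The same holds on the whole unstable side below the ground state if, in addition, $b>0$ or $N\alpha\geq10$. We also show that some restriction on the power is necessary. For $b=0$, $N=1,2$, and $\alpha$ equal to or slightly larger than the mass-critical power $8/N$, there are exponentially decaying traveling waves with negative energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the formation of singularities for the initial value problem
\begin{equation}\label{IBNLS}
\begin{cases}
i\partial_tu+\Delta^2u-|x|^{-b}|u|^\alpha u=0,\qquad t\in\R,\ x\in\R^N,\\
u(0,x)=u_0(x),
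\end{cases}
\end{equation}
where $N\geq1$, $0\leq b<\min\{\frac N2,4\}$ and $\alpha>0$. For $b=0$ this is the focusing biharmonic nonlinear Schr\"odinger equation (BNLS), and for $b>0$ it is its inhomogeneous version (IBNLS). Put $4^*=\frac{8-2b}{N-4}$ if $N\geq5$ and $4^*=\infty$ if $N\leq4$. We always assume $\alpha\leq4^*$. If $\alpha<4^*$, then \eqref{IBNLS} is locally well-posed in $H^2(\R^N)$ and a solution continues as long as its $H^2$ norm is bounded. See Pausader \cite{Pau} for $b=0$ (where $\alpha=4^*$ is also treated), and Guzm\'an--Pastor \cite{GP} and Liu--Zhang \cite{LZ} for $b>0$. The authors of \cite{GP} proved scattering for small data and asked what happens for large data.

Let us review what is known about blow-up. For the second-order NLS, Glassey \cite{Gla} proved that solutions with negative energy and finite variance blow up in finite time, for every mass-critical or mass-supercritical power. His proof uses the variance identity, which has no counterpart for $\Delta^2$. Blow-up for the BNLS was predicted numerically \cite{FIP,BF} and first proved by Boulenger--Lenzmann \cite{BL}, for radial solutions with $N\geq2$ and $\frac8N<\alpha\leq8$. Gou \cite{Gou} treated cylindrically symmetric solutions, and L.~Dinh \cite{LD} recently settled the radial mass-critical case for $N\geq2$.

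When $b>0$, the decay of $|x|^{-b}$ can replace symmetry if $\alpha\leq\frac8N$. See Bai--Saanouni \cite{BS}, and Nguyen--V.~D.~Dinh \cite{ND} for the mass-critical power; the mass-critical case with $b=2$ was studied earlier in \cite{COW}. The arguments of \cite{BL,Gou,LD,BS,ND} localize the virial identity, as in \cite{OT}, and need the potential energy far from the origin to be negligible. To our knowledge, for $b=0$ no blow-up criterion without symmetry was available (compare \cite{XLCWL}), and none was available in dimension one.

Our purpose is to decide whether Glassey's theorem holds for \eqref{IBNLS}. The answer depends on the power. Set
$$
K[u]=\|\Delta u\|_{L^2}^2,\qquad P[u]=\int|x|^{-b}|u|^{\alpha+2}dx,\qquad \sigma=\frac{N\alpha+2b}{8}.
$$
The mass $M[u]=\|u\|_{L^2}^2$ and the energy $E[u]=\frac12K[u]-\frac1{\alpha+2}P[u]$ are conserved. The problem is mass-critical if $\sigma=1$, mass-supercritical if $\sigma>1$, and energy-critical if $\alpha=4^*$. Let $C_*$ be the best constant in the inequality (see \cite{Lin})
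\begin{equation}\label{GN}
P[f]\leq C_*K[f]^{\sigma}M[f]^{\frac{\alpha+2}2-\sigma},
\end{equation}
in which the last exponent is nonnegative. For $\sigma>1$ and $u_0\neq0$, define $K_*$ and $E_*$ by
$$
\frac{2\sigma}{\alpha+2}\,C_*\,M[u_0]^{\frac{\alpha+2}2-\sigma}K_*^{\sigma-1}=1,\qquad E_*=\frac{\sigma-1}{2\sigma}K_*.
$$
These are the values of $K$ and $E$ at a ground state, rescaled to have the mass of $u_0$ when $\alpha<4^*$. The unstable side below the ground state is the set
\begin{equation}\label{T}
E[u_0]<E_*,\qquad K[u_0]>K_*.
\end{equation}
By \eqref{GN}, it contains every $u_0\neq0$ with $E[u_0]\leq0$.

Our results come in two parts. The first part gives blow-up without symmetry. The notion of solution is recalled in Section \ref{sec2}.

\begin{theorem}\label{thmA}
Let $N\geq1$ and assume one of the following conditions:
\begin{itemize}
\item[(i)] $N\alpha+2b\geq10$;
\item[(ii)] $N\alpha+2b>\frac{28}3$ and $E[u_0]\leq0$;
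\item[(iii)] $N\alpha+2b>\frac{28}3$ and $b>0$.
\end{itemize}
If $u_0\in H^2(\R^N)$ satisfies \eqref{T} and $|x|^{2/3}u_0\in L^2(\R^N)$, then \eqref{IBNLS} has no solution on $[0,\infty)$ and none on $(-\infty,0]$. In particular, if $\alpha<4^*$, then $\|\Delta u(t)\|_{L^2}$ tends to infinity in finite time in both time directions.
\end{theorem}

For $b=0$, condition (i) covers every mass-supercritical even integer $\alpha\leq 4^*$. It also covers the energy-critical equation for $5\leq N\leq20$, and (ii) covers it for $N\leq27$. The theorem applies to $N=1$ and to $\alpha>8$, which the radial theory does not reach. For the IBNLS with $b\geq\frac23$, we obtain the entire mass-supercritical range.

\begin{corollary}\label{corA}
Let $b\geq\frac23$ and $\frac{8-2b}N<\alpha\leq4^*$. Then the conclusion of Theorem \ref{thmA} holds for every $u_0\in H^2(\R^N)$ satisfying \eqref{T} and $|x|^{2/3}u_0\in L^2(\R^N)$.
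\end{corollary}

These results are the blow-up counterpart of the non-radial scattering theorems of Campos--Guzm\'an \cite{CG} ($b>0$) and Inui--Komada--Nishimura \cite{IKN} ($b=0$), which concern the region $E[u_0]<E_*$, $K[u_0]<K_*$. Without the weight we have the following alternative, whose second-order analogue is in \cite{DWZ}.

\begin{theorem}\label{thmB}
Let $N\geq1$, $b=0$, $\alpha<4^*$ and $u_0\in H^2(\R^N)$. Assume that $N\alpha\geq10$, or that $N\alpha>9$ and $E[u_0]\leq0$. If \eqref{T} holds, then either the solution blows up in finite positive time, or $\sup_{t\geq0}\|\Delta u(t)\|_{L^2}=\infty$.
\end{theorem}

In the second part we show that these theorems do not extend to all $\sigma\geq1$.

\begin{theorem}\label{thmC}
Let $N\in\{1,2\}$ and $b=0$. There is $\alpha_N>\frac8N$ such that, for every $\alpha\in[\frac8N,\alpha_N)$, the equation in \eqref{IBNLS} has a solution
$$
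u(t,x)=e^{-it}U(x-vte_1),\qquad v>0,\quad U\in H^4(\R^N),\quad |U(x)|\leq Ce^{-c|x|},
$$
with $E[U]<0$.
\end{theorem}

Thus Glassey's theorem is false for the mass-critical and slightly supercritical BNLS in these dimensions. For the slightly supercritical powers, so is the dichotomy between scattering and blow-up below the ground state. In dimension two, radial symmetry cannot be removed from \cite{BL} or \cite{LD}, even for exponentially decaying data. Likewise, $b>0$ cannot be removed from \cite{ND}.

Both parts have the same origin. A wave packet of frequency $\xi$ has momentum proportional to $\xi$ and velocity proportional to $|\xi|^2\xi$. For a superposition, the averages of these two quantities may have opposite signs, and this is what happens in Theorem \ref{thmC}. The effect is limited by the inequality
\begin{equation}\label{eighth}
-\mathbb E[\eta]\,\mathbb E[\eta^3]\leq\tfrac18\,\mathbb E[\eta^4],
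\end{equation}
valid for any real random variable $\eta$. We prove an operator version of \eqref{eighth}. It bounds the growth of $X=(\int|x|^{4/3}|u|^2)^{3/4}$ by a power of the virial $Y=\im\int\bar u\,x\cdot\nabla u$, roughly $X\lesssim Y^{1/(8\sigma-8)}$. Since $Y'\gtrsim(Y/X)^4$, blow-up follows when $\sigma>\frac76$. No decay of the potential energy is needed.

The picture behind Theorem \ref{thmC} is a pair of distant ground states with phase difference $\pi/2$, placed where their oscillating interaction vanishes. Bound states produced by oscillating tails are well known \cite{BA,PA}, and pairs with phase difference $\pi/2$ were observed for the Ginzburg--Landau equation in \cite{AAS}. The new point is the sign of the energy. Our construction is variational and does not need uniqueness or nondegeneracy of the ground state.

We do not claim that the numbers $9$, $\frac{28}3$ and $10$ are optimal. We leave open the intermediate powers, the removal of the weight in Theorem \ref{thmA}, and Theorem \ref{thmC} for $N\geq3$.

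Section \ref{sec2} contains notation and the virial identity. Section \ref{sec3} establishes the moment estimates, and Section \ref{sec4} proves the blow-up results. Theorem \ref{thmC} is proved in Section \ref{sec5}.

\section{\bf Notation and Preliminaries}\label{sec2}

We write $\langle f,g\rangle=\int f\bar g$ and $(f,g)=\re\langle f,g\rangle$, and we put $\kappa=\sigma-1$. A pair $(q,r)$ is $B$-admissible if $\frac4q=\frac N2-\frac Nr$, $2\leq r<\infty$ and $q>2$. A \emph{solution} on an interval $I$ is a function $u\in C(I;H^2)\cap C^1(I;H^{-2})$ which satisfies \eqref{IBNLS} and conserves $M$ and $E$. If $N\geq5$, we also require $u\in L^q_{loc}(I;H^{2,r})$ for all $B$-admissible pairs. This is the class furnished by the local theory.

In Sections \ref{sec2}--\ref{sec4} we assume that $\sigma>1$ and that $u$ is a solution satisfying \eqref{T}. We abbreviate $K=K[u(t)]$, and similarly $P$, $E$, $M$. Implicit constants may depend on $N,\alpha,b,M,E$, but not on $t$ or on the parameters $R,L$ below. Define
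\begin{equation}\label{defV}
\cV=\frac{8\sigma}{\alpha+2}P-4K=4\kappa K-8\sigma E=4\kappa(K-K_*)+8\sigma(E_*-E).
\end{equation}
By \eqref{GN},
\begin{equation}\label{GN2}
\frac{2\sigma}{\alpha+2}P[f]\leq K_*\Big(\frac{K[f]}{K_*}\Big)^{\sigma}\qquad\text{whenever }M[f]\leq M.
\end{equation}

\begin{lemma}\label{trap}
There is $c_0>0$ such that $K>K_*$ and $\cV\geq c_0K$ for all $t\in I$.
\end{lemma}

\begin{proof}
If $K=K_*$ at some time, then \eqref{GN2} gives $E\geq E_*$. Hence $K>K_*$ by continuity. The second claim follows from the last expression in \eqref{defV}.
\end{proof}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $1\leq R\leq L<\infty$ set
$$
\varrho(x)=\Big(R^2+2\int_0^{|x|}r\chi(r/L)\,dr\Big)^{1/2},\qquad a(x)=\varrho\nabla\varrho=x\chi(|x|/L).
$$
Then $\varrho\geq R$, $|\nabla\varrho|\leq\min\{1,|x|/R\}$ and $|\nabla^j\varrho|\lesssim_j\varrho^{1-j}$. The symmetric matrix $\nabla a$ is bounded above by the identity. We define
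$$
W=\int\varrho^{4/3}|u|^2dx,\qquad X=W^{3/4},\qquad Y=\im\int\bar u\,a\cdot\nabla u\,dx.
$$
The equation gives directly
\begin{equation}\label{Wprime}
W'=-2\im\int\big(2\nabla(\varrho^{4/3})\cdot\nabla\bar u+\Delta(\varrho^{4/3})\,\bar u\big)\Delta u\,dx.
\end{equation}
Next we recall the localized virial identity (compare \cite{BL}). Repeated indices are summed.

\begin{lemma}\label{virial}
We have
\begin{equation}\label{vir1}
\begin{split}
Y'={}&-4\re\int\partial_ja_k\,\partial_{jl}u\,\partial_{kl}\bar u
+\int\Big(\alpha\dv a+2b\frac{a\cdot x}{|x|^2}\Big)\frac{|x|^{-b}|u|^{\alpha+2}}{\alpha+2}\\
&+O(L^{-1}\|u\|_{H^2}^2).
\end{split}
\end{equation}
In particular,
\begin{equation}\label{vir2}
Y'\geq\cV-C\int_{|x|>L}|x|^{-b}|u|^{\alpha+2}dx-CL^{-1}K.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=|x|^{-b}|u|^\alpha u$ and $A=a\cdot\nabla+\frac12\dv a$. Formally $Y'=2(Au,F-\Delta^2u)$. Since $A$ is skew-symmetric, the linear part equals
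$$
-2([\Delta,A]u,\Delta u)=-4(\partial_ja_k\,\partial_{jk}u,\Delta u)+O(L^{-1}\|u\|_{H^2}^2).
$$
Integrating by parts here and in $2(Au,F)$ gives \eqref{vir1}, and \eqref{vir2} follows from the upper bound on $\nabla a$.

To justify this, note first that $F\in C(I;H^{-2})$, and that $F\in L^\infty_{loc}(I;L^2)$ if $N\leq4$. If $N\geq5$, let $k=\frac{N+4}{N-4}$ and $m=\frac{2Nk}{N+2}>\frac{2N}{N-4}$. Sobolev's embedding gives $u\in L^{4k}_{loc}(I;L^m)$. If $b\leq1$ or $|x|\geq1$, then $|aF|\lesssim_L|u|+|u|^k$. If $b>1$ and $|x|\leq1$, we use H\"older's inequality and $\frac{b-1}N+\frac{\alpha+1}m<\frac{N+2}{2N}$. Hence $aF\in L^1_{loc}(I;L^2+L^{\frac{2N}{N+2}})$.

Now replace $u$ by $S_\eps u$ in the definition of $Y$, where $S_\eps$ is an even mollifier. The linear part is computed as above and converges as $\eps\to0$. The nonlinear part is $2(AS_\eps^2u,F)+2([S_\eps,A]S_\eps u,F)$. By Friedrichs' lemma, $[S_\eps,A]S_\eps u\to0$ boundedly in $H^2$. The first term tends to $2(Au,F)$ in $L^1_{loc}(I)$, by the bound on $aF$.
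\end{proof}

\section{\bf Moment Estimates}\label{sec3}

In this section we compare the growth of $X$ with that of $Y$. Consider the normalized functions
$$
F_0=\frac{\varrho^{2/3}u}{W^{1/2}},\qquad F_1=\frac{-i\varrho^{1/3}\nabla\varrho\cdot\nabla u}{(WK)^{1/4}},\qquad F_2=\frac{-\Delta u}{K^{1/2}},
$$
so that $\|F_0\|_{L^2}=\|F_2\|_{L^2}=1$. Put
$$
m_1=(F_0,F_1),\qquad m_3=-(F_1,F_2),\qquad m_2(\omega)=\frac1{(WK)^{1/2}}\int\omega\varrho^{2/3}|\nabla u|^2dx,
$$
and $m_2=m_2(1)$. The algebra behind \eqref{eighth} concerns the matrix
$$
H(y_1,y_2,y_3,y_4)=\begin{pmatrix}1&y_1&y_2\\ y_1&y_2&-y_3\\ y_2&-y_3&y_4\end{pmatrix}.
$$
A direct computation shows that
\begin{equation}\label{alg}
\mathbf w^{T}H\mathbf w=y_4-8y_1y_3\qquad\text{for }\mathbf w=(-8y_1^2,\,4y_1,\,1)^T.
\end{equation}

\begin{lemma}\label{gram}
Let $0\leq\omega\leq1$, $|\nabla\omega|\lesssim1$ and $|\Delta\omega|\lesssim R^{-1}$. Then
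\begin{equation}\label{g1}
(\omega F_0,F_2)=m_2(\omega)+O(R^{-1}),\qquad (\omega F_1,F_1)\leq m_2(\omega).
\end{equation}
The numbers $m_1,m_2,m_3$ are bounded, and $H(m_1,m_2,m_3,1)\geq-CR^{-1}$. Moreover,
\begin{equation}\label{g2}
Y=m_1XK^{1/4},\qquad X'=\big(4m_3+O(R^{-1})\big)K^{3/4},
\end{equation}
and
\begin{equation}\label{g3}
\frac{YX'}{X}\leq\Big(\frac12+\frac CR\Big)K.
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives
$$
(\omega\varrho^{2/3}u,-\Delta u)=\int\omega\varrho^{2/3}|\nabla u|^2-\frac12\int\Delta(\omega\varrho^{2/3})|u|^2.
$$
The last term is $O(R^{-1}\int\varrho^{2/3}|u|^2)=O(R^{-1}(MW)^{1/2})$. Since $K>K_*$ and $|\nabla\varrho|\leq1$, we get \eqref{g1}.

Taking $\omega=1$, we see that $m_2$, $\|F_1\|_{L^2}$, $m_1$ and $m_3$ are bounded. Up to $O(R^{-1})$, the matrix $H(m_1,m_2,m_3,1)$ is the Gram matrix of $F_0,F_1,F_2$ with its middle entry increased. This gives the lower bound on $H$, and \eqref{alg} yields $m_1m_3\leq\frac18+O(R^{-1})$.

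The formula for $Y$ holds because $a=\varrho\nabla\varrho$. The first term in \eqref{Wprime} equals $\frac{16}3m_3W^{1/4}K^{3/4}$. Since $|\Delta(\varrho^{4/3})|\lesssim R^{-1}\varrho^{1/3}$, we have
\begin{equation}\label{g4}
\|\Delta(\varrho^{4/3})u\|_{L^2}\lesssim R^{-1}(MW)^{1/4},
\end{equation}
which controls the second term. This proves \eqref{g2}, and \eqref{g3} follows.
\end{proof}

If $E\leq0$, then \eqref{g3} compares $YX'/X$ with $\cV\geq4\kappa K$. For positive energy, $\cV/K$ may be arbitrarily small, and we need the following refinement.

\begin{proposition}\label{key}
Assume that $\kappa\geq\frac14$, or that $\kappa>\frac18$ and $E\leq0$, or that $\kappa>\frac18$ and $b>0$. Then there are $\beta\in(0,1)$ and $R_0\geq1$ such that
\begin{equation}\label{keyineq}
\frac{YX'}X\leq\beta\,\cV\qquad\text{for all }t\in I\text{ and }R_0\leq R\leq L.
\end{equation}
\end{proposition}

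\begin{proof}
Suppose not. Then there are $t_n\in I$ and $L_n\geq R_n\to\infty$ for which \eqref{keyineq} fails with $\beta=1-\frac1n$. Put $k=\cV/(4K)\geq c_0/4$. By \eqref{g2}, along this sequence $m_1m_3+o(1)\geq(1-\frac1n)k$. We pass to a subsequence on which $m_1,m_2,m_3,k$ converge, and denote the limits by the same letters. Then $H(m_1,m_2,m_3,1)\geq0$ and, by \eqref{alg},
\begin{equation}\label{kz}
0<k\leq z:=m_1m_3\leq\tfrac18<\kappa.
\end{equation}
Since $\cV/(4K)=\kappa-2\sigma E/K$, this is impossible if $E\leq0$. If $E>0$, it shows that $K[u(t_n)]$ has a finite limit, which we call $K$. By \eqref{defV},
\begin{equation}\label{kK}
k>\kappa\Big(1-\frac{K_*}K\Big),\qquad \lim_{n\to\infty}\frac{2\sigma}{\alpha+2}P[u(t_n)]=(1+k)K>K_*.
\end{equation}

{\bf Case 1: $b>0$.} Take a smooth partition $\eta_1^2+\eta_2^2=1$ at scale $R^{1/2}$, with $\eta_1=1$ for $|x|\leq R^{1/2}$ and $\eta_1=0$ for $|x|\geq2R^{1/2}$. Since $b>0$ and $u(t_n)$ is bounded in $H^2$,
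$$
P[\eta_1u]=P[u]+o(1),\qquad K[\eta_1u]=\|\eta_1\Delta u\|_{L^2}^2+o(1).
$$
By \eqref{GN2} and \eqref{kK}, $\liminf\|\eta_1\Delta u\|_{L^2}^2\geq K_*$. Hence
$$
\limsup\|\eta_2F_2\|_{L^2}^2\leq1-K_*/K.
$$
Also $\|\eta_1F_1\|_{L^2}\to0$, because $|\nabla\varrho|\leq2R^{-1/2}$ on the support of $\eta_1$.

Consider the Gram matrix of $\eta_2F_0,\eta_2F_1,\eta_2F_2$. Using \eqref{g1} with $\omega=\eta_2^2$ and increasing the diagonal entries, we obtain $H(m_1,\tilde m_2,m_3,1-K_*/K)\geq0$, where $\tilde m_2$ is a limit point of $m_2(\eta_2^2)$. Now \eqref{alg} and \eqref{kK} give $8z\leq1-K_*/K<k/\kappa<8k$, contradicting \eqref{kz}.

{\bf Case 2: $\kappa\geq\frac14$.} We use that multiplication by a phase preserves $M$ and $P$. For $c\in\R$ let $\theta=\frac34c\,(K[u]/W)^{1/4}\varrho^{4/3}$. By \eqref{g4},
$$
-K[u]^{-1/2}e^{-i\theta}\Delta(e^{i\theta}u)=F_2+2cF_1+c^2|\nabla\varrho|^2F_0+O_{L^2}(R^{-1}).
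$$
Expanding the square and using \eqref{g1} with $\omega=|\nabla\varrho|^2$, we find
$$
\limsup_{n\to\infty}\frac{K[e^{i\theta}u]}{K[u]}\leq\tau:=1-4cm_3+6c^2m_2+4|c|^3m_2^{1/2}+c^4.
$$
Apply \eqref{GN2} to $e^{i\theta}u$. In view of \eqref{kK}, this gives
$$
\tau^{\sigma}\geq(1+k)(K_*/K)^\kappa\geq(1+k)(1-k/\kappa)^\kappa.
$$
Since $(\kappa-s)^{-1}\leq4(1+8s)$ for $0\leq s\leq\frac18$, it follows that
\begin{equation}\label{up}
1-\tau\leq-\log\tau\leq\int_0^k\frac{s\,ds}{(1+s)(\kappa-s)}\leq2z^2+\frac{32}3z^3.
\end{equation}

On the other hand, $\det H(m_1,m_2,m_3,1)\geq0$ reads
$$
m_1^2+m_3^2\leq m_2(1-2z-m_2^2).
$$
Therefore $m_1^2\leq\frac12$ and $m_1^2m_2\leq\frac14(1-2z)^2$. Choosing $c=\frac43zm_1$ and using $z\leq\frac18$, we get
$$
1-\tau\geq z^2\Big(\frac{16}3-\frac83(1-2z)^2-\frac{64}{27}z-\frac{64}{81}z^2\Big)\geq\frac83z^2+6z^3.
$$
Together with \eqref{up}, this forces $z\geq\frac17$, contradicting \eqref{kz}.
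\end{proof}

\section{\bf Blow-up}\label{sec4}

We are now ready to prove the results of the first part. Since $\bar u(-t)$ is also a solution, it suffices to consider positive times.

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
Suppose that $u$ is a solution on $[0,\infty)$. We have $\kappa>\frac16$, and Proposition \ref{key} applies. Fix $\gamma\in(\frac1{8\kappa},\frac34)$. Then fix $R\geq R_0$ so large that the constant in \eqref{g3} satisfies $\frac12+\frac CR<4\kappa\gamma$.

We first let $L\to\infty$. By assumption $X(0)$ is bounded uniformly in $L$, and $|X'|\lesssim K^{3/4}$ by \eqref{g2}. Since $m_2\lesssim1$, monotone convergence shows that $\langle x\rangle^{2/3}u$ and $\langle x\rangle^{1/3}\nabla u$ belong to $L^\infty_{loc}([0,\infty);L^2)$. By dominated convergence and \eqref{Wprime}, the functions $X$, $X'$ and $Y$ converge pointwise and locally boundedly. We keep the same names for the limits. Then $X$ is locally Lipschitz, \eqref{g3} and \eqref{keyineq} hold almost everywhere, and \eqref{vir1} and \eqref{g2} give
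\begin{equation}\label{ode}
Y'=\cV\geq c_0K,\qquad K\gtrsim(Y/X)^4.
\end{equation}

Since $K>K_*$, we have $Y(t)\to\infty$. For large $t$, \eqref{keyineq} reads $X'/X\leq\beta Y'/Y$, so $X\leq CY^\beta$. By \eqref{ode}, $K\geq cY^{4(1-\beta)}\to\infty$. Consequently $Y'/K\to4\kappa$, and \eqref{g3} gives $X'/X\leq\gamma Y'/Y$ for large $t$. Thus $X\leq CY^\gamma$ and
$$
Y'\geq c\,Y^{4(1-\gamma)}\qquad\text{for all large }t.
$$
As $4(1-\gamma)>1$, the function $Y$ becomes infinite in finite time, which is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corA}]
If $\alpha>\frac8N$, then condition (iii) of Theorem \ref{thmA} holds. If $\alpha\leq\frac8N$, we use the known argument (compare \cite{BS}). The integral in \eqref{vir2} is $O(L^{-b}K^{N\alpha/8})=O(L^{-b}K)$, so $Y'\geq\frac{c_0}2K$ for a fixed large $L$. Since $K>K_*$ and $|Y|\lesssim_LK^{1/4}$, we get $Y'\geq c(1+Y^4)$. This excludes global existence.
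\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
Suppose that $u$ exists on $[0,\infty)$ and that $K$ is bounded. Constants may now depend on this bound. Take $\beta$ and $R=R_0$ from Proposition \ref{key}, and fix $\beta'\in(\beta,1)$. By \eqref{g2}, $|X'|\lesssim1$ and $|Y|\lesssim X$. By dominated convergence, $X(0)=o(L)$ as $L\to\infty$. For $0\leq t\leq\eta L$ we therefore have
$$
\int_{|x|>L}|u|^2dx\leq(X/L)^{4/3}\lesssim(\eta+o(1))^{4/3}.
$$
Since $\alpha<4^*$, interpolation and \eqref{vir2} show that, for a small fixed $\eta>0$ and all large $L$,
$$
Y'\geq\beta'\cV\geq\beta'c_0K_*\qquad\text{on }[0,\eta L].
$$

Let $t_1=C_1X(0)$, with $C_1$ independent of $L$ and so large that $Y(t_1)\geq X(0)$. Then $X(t_1)$ and $Y(t_1)$ are both comparable to $X(0)$. Integrating \eqref{keyineq} on $[t_1,\eta L]$ gives
$$
\frac{Y(\eta L)}{Y(t_1)}\lesssim\frac{X(\eta L)}{X(t_1)}\leq\Big(\frac{Y(\eta L)}{Y(t_1)}\Big)^{\beta/\beta'}.
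$$
Hence $Y(\eta L)\lesssim Y(t_1)=o(L)$. This contradicts $Y(\eta L)\gtrsim\eta L-t_1$.
\end{proof}

\section{\bf Traveling Waves with Negative Energy}\label{sec5}

This section is devoted to Theorem \ref{thmC}, so $N\in\{1,2\}$ and $b=0$. Put
$$
p_0=2+\tfrac8N\in\{6,10\},\qquad p=\alpha+2\in[p_0,p_0+1],\qquad q=\tfrac p{p-1}\leq\tfrac65.
$$
Constants are uniform in $p$. If $N=2$, all function spaces consist of functions that are even in $x_2$. We use the norm $\|w\|_{H^2}^2=\|\Delta w\|_{L^2}^2+\|w\|_{L^2}^2$ and the dual norm on $H^{-2}\supset L^q$. The profile must solve
\begin{equation}\label{TW}
\cL_vU=|U|^{p-2}U,\qquad\cL_v=\Delta^2+1-iv\partial_1.
\end{equation}
We look for the dual unknown $|U|^{p-2}U$ in the form $h+h^*$, where $h^*(x)=\overline{h(-x)}$ and $h$ is supported in $\Omega=\{x_1>0\}$. For small $v$, define
$$
\cA_v(h)=\langle\cL_v^{-1}h,h\rangle\in\R,\qquad\cB_v(h)=\langle\cL_v^{-1}h,h^*\rangle\in\mathbb C.
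$$
The operator $\cL_v$ commutes with $h\mapsto h^*$, and
\begin{equation}\label{split}
\cA_v(h+h^*)=2\cA_v(h)+2\re\cB_v(h),\qquad\cB_v(e^{i\theta}h)=e^{2i\theta}\cB_v(h).
\end{equation}
We will obtain $h$ as a local maximizer of $\cA_v-|\cB_v|$ on the unit ball of $L^q(\Omega)$.

\subsection{The kernels}
Let $\nu=1/\sqrt2$ and $\zeta=\nu(1+i)$. The kernel $\Gamma$ of $(-\Delta-i)^{-1}$ is $\frac i{2\zeta}e^{i\zeta|x|}$ if $N=1$, and $\frac i4H^{(1)}_0(\zeta|x|)$ if $N=2$. Thus, for a constant $c_N\neq0$,
\begin{equation}\label{Gam}
\Gamma(x)=c_N|x|^{-\frac{N-1}2}e^{i\zeta|x|}(1+o(1))\qquad\text{as }|x|\to\infty.
\end{equation}
The kernel of $\cL_0^{-1}$ is $G=\im\Gamma$. The identity
$$
\frac{\xi_1}{(1+|\xi|^4)^2}=\frac14\,\partial_{\xi_1}\frac{|\xi|^2}{1+|\xi|^4}+\frac{\xi_1}{2(1+|\xi|^4)}
$$
shows that the kernel of $\partial_v\cL_v^{-1}|_{v=0}$ is $iJ$, where $J=\frac14x_1\re\Gamma+\frac12\partial_1G$ is real and odd. With $\Phi(x)=\langle x\rangle^{-\frac{N-1}2}e^{-\nu|x|}$, we have $|G|+|\nabla G|\lesssim\Phi$ and $|J|\lesssim\langle x\rangle\Phi$.

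Write $G[h]=\iint G(x+y)h(x)h(y)\,dx\,dy$, and define $J[h]$ in the same way. The operator $\cL_v^{-1}:H^{-2}\to H^2$ is smooth in $v$. Hence, for $\|h\|_{L^q}\leq1$,
\begin{equation}\label{expand}
\begin{aligned}
\cA_v(h)&=\cA_0(h)+O(|v|\|\im h\|_{L^q}+v^2),&\partial_v\cA_v(h)&=O(\|\im h\|_{L^q}+|v|),\\
\cB_v(h)&=G[h]-ivJ[h]+O(v^2),&\partial_v\cB_v(h)&=-iJ[h]+O(|v|).
\end{aligned}
\end{equation}
In the first line we used that $\langle J*f,f\rangle=0$ for real $f$.

\subsection{Ground states and almost optimizers}
Let $\Lambda_p=\sup\{\cA_0(h):\|h\|_{L^q}\leq1\}$ and $\Lambda=\Lambda_{p_0}$. By duality, $\Lambda_p$ is the best constant in $\|w\|_{L^p}^2\leq\Lambda_p\|w\|_{H^2}^2$. The functions $p\mapsto\|w\|_{L^p}$ are equicontinuous for $w$ in bounded subsets of $H^2$, so $\Lambda_p$ is continuous in $p$.

We use two known facts about this Sobolev inequality for $p=p_0$, without the evenness restriction.
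\begin{itemize}
\item Normalized optimizing sequences are precompact in $H^2$ up to translations, by the concentration-compactness principle \cite{Lions}.
\item Since $p_0$ is an even integer, every optimizer is, up to a translation and a constant factor, a real radial function $Q$ with $\widehat Q\geq0$ (Lenzmann--Sok \cite[Theorems 2 and 3]{LS}).
\end{itemize}
In particular, the evenness restriction does not change $\Lambda$. We normalize these functions by $\|Q\|_{H^2}^2=\Lambda$, and let $\cG$ be the set of all
$$
g=\cL_0Q=\Lambda^{1-p_0}Q^{p_0-1}.
$$
Then $\|g\|_{L^{p_0'}}=1$, $\cA_0(g)=\Lambda$ and $g(0)>0$. The set $\cG$ is compact in $H^{-2}$.

From now on $p=p_n\to p_0$ is a sequence, and we often omit the index $n$. For $\|h\|_{L^q}\leq1$ we set $\delta(h)=\Lambda_p-\cA_0(h)$. We call $h$ \emph{normalized} if $\int h\,(G*h)\,dx$ is real and nonnegative. This can always be arranged by a constant phase.

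\begin{lemma}\label{almost}
Let $\|h_n\|_{L^q}\leq1$, with $h_n$ normalized and $\delta=\delta(h_n)\to0$.
\begin{itemize}
\item[(i)] For large $n$,
$$
\delta(\re h_n)+\|\im h_n\|_{L^q}^2+\int|h_n|^{q-2}(\im h_n)^2dx\lesssim\delta.
$$
\item[(ii)] Along a subsequence, there are $t_n\in\R$, $g\in\cG$ and a sign such that $\pm h_n(\cdot+t_ne_1)\to g$ in $H^{-2}$.
\item[(iii)] Suppose that $h_n\to g\in\cG$ in $H^{-2}$, and put
$$
\mu(r)=\|h_n\|_{L^q(|x|\geq r)},\qquad\ell(r)=\|G*(1_{|x|<r}h_n)\|_{L^p(|x|\geq r)}.
$$
Then, for large $n$ and all integers $r\geq0$,
$$
\mu(r)\lesssim e^{-4\nu r}+\delta^{5/6},\qquad\ell(r)\lesssim e^{-4\nu r/5}+\delta^{5/6}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use a quantitative form of the familiar averaging over phases. Write $h=h_n$. Since $h$ is normalized, $\re h$ and $\im h$ are orthogonal in $H^{-2}$, and $t=\cA_0(\im h)/\cA_0(h)\leq\frac12$. Let
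$$
\Psi(t)=\int_0^{2\pi}\big((1-t)\cos^2\theta+t\sin^2\theta\big)^{q/2}d\theta.
$$
This function is concave, and $\Psi(\frac12)>\Psi(0)$ by Jensen's inequality. So $\Psi(t)\geq(1+ct)\Psi(0)$ on $[0,\frac12]$, uniformly in $q$. Now
$$
\Psi(0)\geq\Psi(0)\|h\|_{L^q}^q=\int_0^{2\pi}\|\re(e^{i\theta}h)\|_{L^q}^q\,d\theta\geq\Big(\frac{\cA_0(h)}{\Lambda_p}\Big)^{q/2}\Psi(t).
$$
Hence $t\lesssim\delta$. It follows that $\delta(\re h)\lesssim\delta$ and $\|\re h\|_{L^q}^q\geq1-C\delta$. By concavity, $|h|^q-|\re h|^q\geq\frac q2|h|^{q-2}(\im h)^2$, which bounds the integral in (i). By H\"older's inequality, that integral dominates $\|\im h\|_{L^q}^2$.

(ii) The functions $w_n=\cL_0^{-1}h_n$ satisfy $\|w_n\|_{H^2}^2=\cA_0(h_n)\leq\|w_n\|_{L^p}$. So they form an optimizing sequence for $p_0$, and the two facts above apply. If $N=2$, evenness keeps the translations in $x_2$ bounded and centers the limit on the $x_1$-axis. The normalization forces the limiting phase to be $\pm1$.

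(iii) Let $y_r=\sum_{j=0}^{r-1}e^{-\nu(r-j)}\mu(j)$. We have $\|G\|_{L^{p/2}(|x|\geq s)}\lesssim e^{-\nu s}$, so Young's inequality on unit shells gives $\ell(r)\lesssim y_r$. Splitting $h_n$ at $|x|=r$, we obtain
$$
\Lambda_p-\delta\leq\Lambda_p(1-\mu(r)^q)+\Lambda_p\mu(r)^2+2\mu(r)\ell(r).
$$
When $\mu(r)$ is small, this implies $\mu(r)^q\lesssim\delta+\mu(r)y_r$. Since $\frac1{q-1}=p-1\geq5$, we get
\begin{equation}\label{mu}
\mu(r)\lesssim\delta^{5/6}+y_r^5.
\end{equation}
Testing $h_n$ against a function in $C_c^\infty$ which almost norms $g$, we see that $\mu(r)$, and hence $y_r$, is as small as we wish once $r$ and $n$ are large. For such $r$ and $n$, \eqref{mu} gives
$$
y_{r+1}=e^{-\nu}(y_r+\mu(r))\leq e^{-4\nu/5}y_r+C\delta^{5/6}.
$$
Therefore $y_r\lesssim e^{-4\nu r/5}+\delta^{5/6}$, and \eqref{mu} completes the proof.
\end{proof}

The tail of a ground state is described by the amplitude
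$$
\fa(g)=\int g(x)e^{i\zeta x_1}dx.
$$
By Lemma \ref{almost}(iii) with $p=p_0$ and $\delta=0$, it is well defined and continuous on $\cG$. The next lemma is our substitute for uniqueness.

\begin{lemma}\label{amp}
The function $\fa$ does not vanish on $\cG$ and has a continuous argument on $\cG$.
\end{lemma}

\begin{proof}
We first claim that $\fa(g_1)+\fa(g_2)\neq0$ for all $g_1,g_2\in\cG$. Let $Q_k=G*g_k=O(e^{-\nu|x|})$ and $w=Q_1+Q_2$. Then $\cL_0w=g_1+g_2=Vw$, where $V$ is radial, continuous and exponentially decaying. Let $j(x)$ be the mean of $e^{i\zeta y_1}$ over $|y|=|x|$, so that $|j(x)|\leq e^{\nu|x|}$. For radial $\varphi$, the mean value property of the Helmholtz equation gives
$$
\Gamma*\varphi(x)=\Gamma(x)\int_{|y|<|x|}j\varphi\,dy+j(x)\int_{|y|>|x|}\Gamma\varphi\,dy.
$$
If $\fa(g_1)+\fa(g_2)=\int jVw$ vanishes, then
$$
w(x)=\im\int_{|y|>|x|}\big(j(x)\Gamma(y)-\Gamma(x)j(y)\big)V(y)w(y)\,dy.
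$$
Thus $S(r)=\sup_{|x|\geq r}e^{\nu|x|}|w(x)|$ satisfies $S(r)\leq CS(r)\int_{|y|>r}|V|$ for $r\geq1$, and $w$ vanishes for large $|x|$. By uniqueness for the radial ODE, $w\equiv0$. This contradicts $w(0)>0$ and proves the claim.

Hence the compact set $\fa(\cG)$ has an open neighborhood $O\subset\mathbb C$ with $O\cap(-O)=\emptyset$. Let $\gamma$ be a closed curve in $O$, and let $z_0,z_1$ be points of $\gamma$ of least and greatest modulus. The segment $[0,-z_0]$, the curve $-\gamma$ and the ray $\{-tz_1:t\geq1\}$ join $0$ to $\infty$ without meeting $\gamma$. So $\gamma$ has winding number zero about the origin. Therefore $O$ carries a continuous argument.
\end{proof}

\subsection{The interaction}
Let $\vartheta:\cG\to\R$ be a continuous argument of $c_N\fa(g)^2$, and set
$$
D=D_n=\frac{n\pi}\nu,\qquad d_n(g)=D_n-\frac{\vartheta(g)}{2\nu},\qquad\eps=\eps_n=\Phi(2D_ne_1).
$$
By \eqref{Gam}, for $g\in\cG$ and $s\in\R$ there is $\lambda=\lambda(g,s)>0$ such that
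\begin{equation}\label{phase}
\eps^{-1}\,\Gamma\big(2(d_n(g)+s)e_1\big)\,\fa(g)^2\longrightarrow\lambda e^{2i\nu s}.
\end{equation}
We also record a consequence of Lemma \ref{almost}(iii). If $\delta\lesssim D\eps^2$ and $r=D+O(1)$, then $\delta^{5/6}\lesssim De^{-10\nu D/3}$. Since $\frac{10}3+\frac45>4$, we get
\begin{equation}\label{tails}
\mu(j)\lesssim e^{-3\nu j}\quad(0\leq j\leq r),\qquad\mu(r)\big(\mu(r)+\ell(r)\big)=o(\eps^2).
\end{equation}

\begin{lemma}\label{inter}
Let $h_n\in L^q(\Omega)$ be normalized, with $\|h_n\|_{L^q}\leq1$ and $\delta(h_n)\lesssim D\eps^2$. Suppose that $h_n(\cdot+(d_n(g)+s)e_1)\to g$ in $H^{-2}$, for some $g\in\cG$ and $s\in\R$. Then
\begin{gather*}
\re G[h_n]=\eps\big(\lambda\sin(2\nu s)+o(1)\big),\qquad\im G[h_n]=O(D^{1/2}\eps^2),\\
J[h_n]=\tfrac12D\eps\big(\lambda\cos(2\nu s)+o(1)\big).
\end{gather*}
\end{lemma}

\begin{proof}
Let $d=d_n(g)+s$, $r=\lfloor d\rfloor$ and $k=1_{|x|<r}\,h_n(\cdot+de_1)$. Replace $h_n$ by $k(\cdot-de_1)$. Since $-\Omega\subset\{|x-de_1|\geq r\}$, \eqref{tails} shows that this changes $G[h_n]$ by $O(\mu(r)\ell(r)+\mu(r)^2)=o(\eps^2)$. It changes $J[h_n]$ by $O(\mu(r))=o(\eps)$.

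Put $m(x)=e^{11\nu|x|/10}$. For $|x|,|y|<r$ we have
$$
|G(2de_1+x+y)|+D^{-1}|J(2de_1+x+y)|\lesssim\eps\,m(x)m(y).
$$
By \eqref{tails}, H\"older's inequality on unit shells, and $3(2-q)\geq\frac{12}5>\frac{11}5$,
$$
\int_{|x|\geq j}m|k|\,dx\lesssim e^{-\nu j},\qquad\int m^2|k|^{2-q}dx\lesssim1.
$$
The Cauchy--Schwarz inequality and Lemma \ref{almost}(i) now give $\int m|\im k|\lesssim D^{1/2}\eps$. Hence the terms containing $\im k$ contribute $O(D^{1/2}\eps^2)$ to $G[h_n]$ and $o(D\eps)$ to $J[h_n]$. In particular, the bound on $\im G[h_n]$ holds.

It remains to treat $\re k$. By \eqref{Gam}, locally uniformly in $z\in\R^N$,
\begin{align*}
G(2de_1+z)&=\im\big(\Gamma(2de_1)e^{i\zeta z_1}\big)+o(\eps),\\
J(2de_1+z)&=\tfrac12D\re\big(\Gamma(2de_1)e^{i\zeta z_1}\big)+o(D\eps).
\end{align*}
The uniform tail bound on $m|k|$ allows us to integrate these expansions. It also gives $\int(\re k)e^{i\zeta x_1}dx\to\fa(g)$. We conclude by \eqref{phase}.
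\end{proof}

\subsection{Construction of the waves}
Denote the momentum by $\Pi[U]=\langle-i\partial_1U,U\rangle$.

\begin{proposition}\label{constr}
Let $p_n\geq p_0$ and $p_n\to p_0$. Along a subsequence, \eqref{TW} with $p=p_n$ and $v=\eps_n$ has a solution $U_n$ with $\|U_n\|_{H^2}\lesssim1$ and $\Pi[U_n]\gtrsim D_n\eps_n$.
\end{proposition}

\begin{proof}
Throughout, $v=\eps$ and $\cF_v=\cA_v-|\cB_v|$. We pass to subsequences freely.

{\bf Step 1: The constraint.} Define
$$
\cC_n(h)=\max_{g\in\cG}\big|\langle\cL_0^{-1}h,\,g(\cdot-d_n(g)e_1)\rangle\big|.
$$
Since $\cG$ is compact and $\vartheta$ is continuous, $\cC_n$ is weakly sequentially continuous on $H^{-2}$. It is also Lipschitz, uniformly in $n$.

The number $\cC_n\big(g(\cdot-(d_n(g)+s)e_1)\big)$ is independent of $n$ and continuous in $(g,s)$. It is at most $\Lambda$, and it tends to zero uniformly in $g$ as $|s|\to\infty$. It equals $\Lambda$ only if $s=0$. Indeed, equality means that
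$$
g(\cdot-(d_n(g)+s)e_1)=e^{i\theta}g'(\cdot-d_n(g')e_1)
$$
for some $\theta\in\R$ and $g'\in\cG$. Then the centers of symmetry agree, and $g=g'$ because $g(0),g'(0)>0$. Hence $s=0$. It follows that, for every sufficiently small $\rho>0$,
\begin{equation}\label{window}
\cC_n\big(g(\cdot-(d_n(g)+s)e_1)\big)\leq(1-2\rho)\Lambda\qquad\text{for }g\in\cG,\ |s|\geq1.
\end{equation}
We fix a small $\rho$, independent of $n$, and put
$$
\mathcal U_n=\{h\in L^q(\Omega):\|h\|_{L^q}\leq1,\ \cC_n(h)\geq(1-\rho)\Lambda\},\qquad S_n=\sup_{\mathcal U_n}\cF_v.
$$

{\bf Step 2: $S_n\geq\Lambda_p-CD\eps^2$.} By Lemma \ref{almost}(i) and (ii), there are real $f_n$ with $\|f_n\|_{L^q}\leq1$, $\delta(f_n)\leq\eps^2$ and $f_n\to g\in\cG$ in $H^{-2}$. Let $r=\lfloor d_n(g)\rfloor-1$. For $|s|\leq1$, let $f_{n,s}$ be the translate of $1_{|x|<r}f_n$ by $(d_n(g)+s)e_1$. Then $f_{n,s}\in L^q(\Omega)$, and $\delta(f_{n,s})\lesssim\eps^2$ by \eqref{tails}.

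For each fixed $s\in(0,1]$, Lemma \ref{inter} gives $G[f_{n,-s}]<0<G[f_{n,s}]$ for large $n$. So there are $s_n\to0$ with $G[f_{n,s_n}]=0$. Since $\cC_n(f_{n,s_n})\to\Lambda$, we have $f_{n,s_n}\in\mathcal U_n$. By \eqref{expand} and Lemma \ref{inter}, $\cF_v(f_{n,s_n})\geq\Lambda_p-CD\eps^2$.

{\bf Step 3: $S_n$ is attained.} Fix $n$ large, and let $h^j\rightharpoonup h$ be a maximizing sequence. Then $h\in\mathcal U_n$. As $\cC_n(h)\leq(\Lambda\Lambda_p)^{1/2}\|h\|_{L^q}$, we have $t:=1-\|h\|_{L^q}^q\lesssim\rho$.

By Rellich's theorem, $1_{|x|<r}(h^j-h)\to0$ in $H^{-2}$ for every $r$. By weak lower semicontinuity,
$$
\limsup_{j\to\infty}\|h^j\|_{L^q(|x|\geq r)}^q\leq1-\|h\|^q_{L^q(|x|<r)}.
$$
Letting $r\to\infty$, we get $\limsup_j\|h^j-h\|_{H^{-2}}\lesssim t^{1/q}$. The cross terms between $h$ and $h^j-h$ in $\cA_v$ and $\cB_v$ tend to zero. Since $h/\|h\|_{L^q}\in\mathcal U_n$, it follows that
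$$
S_n\leq\cF_v(h)+Ct^{2/q}\leq(1-t)S_n+Ct^{5/3}.
$$
Here $S_n\geq\Lambda/2$ and $C$ is independent of $n$ and $\rho$. So $t=0$ if $\rho$ was chosen small. Thus $h_n:=h$ is a maximizer and $\|h_n\|_{L^q}=1$. We take it normalized.

{\bf Step 4: Properties of the maximizer.} Let $\delta=\delta(h_n)$. Step 2 and \eqref{expand} show first that $\delta\to0$. Then, with Lemma \ref{almost}(i), they give $\delta+|\cB_v(h_n)|\lesssim D\eps^2+\eps\delta^{1/2}$. Hence
\begin{equation}\label{small}
\delta+|\cB_v(h_n)|\lesssim D\eps^2.
\end{equation}
By Lemma \ref{almost}(ii), after a change of sign, $h_n(\cdot+(d_n(g)+s_n)e_1)\to g$ for some $g\in\cG$ and $s_n\in\R$. By \eqref{window}, $|s_n|\leq1$ for large $n$, and we may assume $s_n\to s$. Lemma \ref{inter} and \eqref{expand} give
$$
\re\cB_v(h_n)=\eps\big(\lambda\sin(2\nu s)+o(1)\big).
$$
Since $2\nu<\pi$, \eqref{small} forces $s=0$. Hence $\cC_n(h_n)\to\Lambda$, so the constraint on $\cC_n$ is inactive. The same two formulas give
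$$
\im\cB_v(h_n)=-\tfrac12D\eps^2(\lambda+o(1)),\qquad\partial_v\cB_v(h_n)=-\tfrac i2D\eps(\lambda+o(1)).
$$
In particular $\cB_v(h_n)\neq0$ and, by \eqref{small},
$$
\partial_v|\cB_v(h_n)|=\frac{\lambda D\eps}2\cdot\frac{-\im\cB_v(h_n)}{|\cB_v(h_n)|}+o(D\eps)\gtrsim D\eps.
$$
On the other hand, $\partial_v\cA_v(h_n)=O(D^{1/2}\eps)$ by \eqref{expand} and Lemma \ref{almost}(i). Therefore
\begin{equation}\label{sign}
-\partial_v\cF_v(h_n)\gtrsim D\eps.
\end{equation}

{\bf Step 5: The equation.} Multiply $h_n$ by a constant phase so that $\cB_v(h_n)<0$. It is still a maximizer, and \eqref{sign} is unchanged. At this point, $-|\cB_v|$ and $\re\cB_v$ have the same first derivatives in $h$ and in $v$.

Put $Z=\cL_v^{-1}(h_n+h_n^*)$. The Euler--Lagrange equation is $Z=S_n|h_n|^{q-2}h_n$ in $\Omega$. Since $Z=Z^*$, we obtain $\cL_vZ=S_n^{1-p}|Z|^{p-2}Z$ in $\R^N$. By \eqref{split} and \eqref{sign},
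$$
\Pi[Z]=-\partial_v\cA_v(h_n+h_n^*)=-2\partial_v\cF_v(h_n)\gtrsim D\eps.
$$
As $S_n\to\Lambda$, the function $U_n=S_n^{-\frac{p-1}{p-2}}Z$ has the required properties.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmC}]
Let $U\in H^2$ solve \eqref{TW} with $v$ small. Then $U\in H^4$, $U$ tends to zero at infinity, and $e^{-it}U(x-vte_1)$ solves the equation in \eqref{IBNLS}. The symbol of $\cL_v^{-1}$ is analytic and integrable in a complex tube around $\R^N$, so its kernel is $O(e^{-2c|x|})$ for some $c>0$. With $\phi_j=\min\{e^{c|x|},j\}$ we get
$$
\|\phi_jU\|_{L^\infty}\leq C\|\phi_j|U|^{\alpha+1}\|_{L^\infty}\leq C'+\tfrac12\|\phi_jU\|_{L^\infty},
$$
where $C'$ is independent of $j$. Hence $U$ decays exponentially.

Pair \eqref{TW} with $a\cdot\nabla U+\frac12(\dv a)U$, with $a$ as in Section \ref{sec2}, and let $L\to\infty$. This gives the Pohozaev identity $v\Pi[U]=\frac{N\alpha}{\alpha+2}P[U]-4K[U]$, that is,
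\begin{equation}\label{poho}
N\alpha\,E[U]=\tfrac N2(p-p_0)K[U]-v\,\Pi[U].
\end{equation}

Suppose now that the theorem is false. Then for every large $n$ there is $p_n\in[p_0,p_0+\eps_n^2]$ for which no wave as in the statement exists. Let $U_n$ be given by Proposition \ref{constr}. By \eqref{poho},
$$
N\alpha\,E[U_n]\leq C\eps_n^2-cD_n\eps_n^2<0
$$
for large $n$ in the subsequence. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAS} N.~N. Akhmediev, A.~Ankiewicz and J.~M. Soto-Crespo, Multisoliton solutions of the complex Ginzburg--Landau equation, \emph{Phys. Rev. Lett.} 79 (1997).

\bibitem{BS} R.~Bai and T.~Saanouni, Finite time blow-up of non-radial solutions for some inhomogeneous Schr\"odinger equations, arXiv:2306.15210.

\bibitem{BF} G.~Baruch and G.~Fibich, Singular solutions of the $L^2$-supercritical biharmonic nonlinear Schr\"odinger equation, \emph{Nonlinearity} 24 (2011).

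\bibitem{BL} T.~Boulenger and E.~Lenzmann, Blowup for biharmonic NLS, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 503--544.

\bibitem{BA} A.~V. Buryak and N.~N. Akhmediev, Stability criterion for stationary bound states of solitons with radiationless oscillating tails, \emph{Phys. Rev. E} 51 (1995).

\bibitem{CG} L.~Campos and C.~M. Guzm\'an, Scattering for the non-radial inhomogenous biharmonic NLS equation, arXiv:2107.12359.

\bibitem{COW} Y.~Cho, T.~Ozawa and C.~Wang, Finite time blowup for the fourth-order NLS, \emph{Bull. Korean Math. Soc.} 53 (2016).

\bibitem{LD} L.~Dinh, Finite-time blow-up of radial negative-energy solutions for the mass-critical biharmonic nonlinear Schr\"odinger equation, arXiv:2612.08503.

\bibitem{DWZ} D.~Du, Y.~Wu and K.~Zhang, On blow-up criterion for the nonlinear Schr\"odinger equation, \emph{Discrete Contin. Dyn. Syst.} 36 (2016).

\bibitem{FIP} G.~Fibich, B.~Ilan and G.~Papanicolaou, Self-focusing with fourth-order dispersion, \emph{SIAM J. Appl. Math.} 62 (2002).

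\bibitem{Gla} R.~T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, \emph{J. Math. Phys.} 18 (1977).

\bibitem{Gou} T.~Gou, Blowup of cylindrically symmetric solutions for biharmonic NLS, arXiv:2205.08167.

\bibitem{GP} C.~M. Guzm\'an and A.~Pastor, On the inhomogeneous biharmonic nonlinear Schr\"odinger equation: local, global and stability results, \emph{Nonlinear Anal. Real World Appl.} 56 (2020).

\bibitem{IKN} T.~Inui, K.~Komada and K.~Nishimura, Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity, arXiv:2610.05802.

\bibitem{LS} E.~Lenzmann and J.~Sok, A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order, \emph{Int. Math. Res. Not.} (2021); arXiv:1805.06294.

\bibitem{Lin} C.-S. Lin, Interpolation inequalities with weights, \emph{Comm. Partial Differential Equations} 11 (1986).

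\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, I and II, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

\bibitem{LZ} X.~Liu and T.~Zhang, Bilinear Strichartz's type estimates in Besov spaces with application to inhomogeneous nonlinear biharmonic Schr\"odinger equation, \emph{J. Differential Equations} 296 (2021).

\bibitem{ND} N.~U.~C. Nguyen and V.~D. Dinh, Nonradial finite-time blow-up for the mass-critical inhomogeneous biharmonic NLS, arXiv:2610.24244.

\bibitem{OT} T.~Ogawa and Y.~Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, \emph{J. Differential Equations} 92 (1991).

\bibitem{PA} R.~Parker and A.~Aceves, Multi-pulse solitary waves in a fourth-order nonlinear Schr\"odinger equation, arXiv:2009.01647.

\bibitem{Pau} B.~Pausader, Global well-posedness for energy critical fourth-order Schr\"odinger equations in the radial case, \emph{Dyn. Partial Differ. Equ.} 4 (2007).

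\bibitem{XLCWL} R.~Xu, Q.~Lin, S.~Chen, G.~Wen and W.~Lian, Difficulties in obtaining finite time blowup for fourth-order semilinear Schr\"odinger equations in the variational method frame, \emph{Electron. J. Differential Equations} (2019), No.~83.

\end{thebibliography}

\end{document}
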